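\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Fq}{\F_q}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
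\newcommand{\Fr}{\mathrm{Fr}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[A Drinfeld--Vl\u{a}du\c{t} bound for Seshadri constants]
{A Drinfeld--Vl\u{a}du\c{t} bound for Seshadri constants,
and towers of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We extend the Drinfeld--Vl\u{a}du\c{t} bound to varieties of any
  dimension $d$ over $\Fq$, as a lower bound for the Seshadri constant
  of the canonical class along the set of all rational points. In a
  family where the Seshadri constants at single points go to infinity,
  this constant is asymptotically at least an explicit number
  $\sigma_d(q)$, equivalent to $(d+1)q^{-d/(d+1)}$ for large $q$. For
  $d=1$ this is exactly the classical bound. For every $d$, unitary
  Shimura varieties show that both the exponent and the leading
  constant are optimal. We deduce Ihara's inequality for large split
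  \'etale towers in any dimension. We also deduce a generic bound for
  the minimum distance of codes from surfaces in which the known factor
  $q+1$ drops to its optimal size $q^{2/3}/3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The asymptotic theory of curves over $\Fq$ is governed by Ihara's
constant $A(q)$, the upper limit of the ratio of the number of rational
points to the genus. Drinfeld and Vl\u{a}du\c{t} \cite{DV} proved that
$A(q)\leq\sqrt q-1$. When $q$ is a square, Shimura curves reach this
value \cite{Ihara81,TVZ}, and this is the source of the best known
algebraic geometry codes. For an infinite \'etale tower, Ihara
\cite{Ihara83} obtained a finer inequality which involves the totally
split points of all degrees.

In higher dimension, the number of rational points has mostly been
compared with Betti numbers. Lachaud and Tsfasman \cite{LT} developed
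explicit formulae in this setting, and Papikian \cite{Papikian} computed
the asymptotics for modular varieties of $\mathcal D$--elliptic sheaves.
He observed that on these varieties the explicit formulae give
essentially no more than the Weil--Deligne bound. Moreover, for coding
theory one needs to know not only how many rational points there are,
but also how many of them a divisor can contain. Since the work of
S.~H. Hansen \cite{Hansen}, it is known that this is controlled by a
Seshadri constant along the set of evaluation points.

Couvreur, Lebacque and Perret \cite{CLP} started a systematic study of
codes from towers of surfaces. Their generic estimate comes from the
forms $x_i^qx_j-x_ix_j^q$, which cut out the rational points of a
projective space. These forms show that a very ample divisor has
Seshadri constant at least $1/(q+1)$ along the rational points. The
outcome is that surfaces with a very ample canonical class $K$ and $N$
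rational points give good codes when $N/K^2$ stays above $2(q+1)$. This
threshold is high: as is noted in \cite{CLP}, the product of two optimal
families of curves misses it. The same article asks which surfaces carry
infinite split towers, and what should replace the genus in an
asymptotic theory of surfaces. Recently, Maeda \cite{Maeda} constructed
good codes from towers of Siegel varieties by using their special
geometry. To our knowledge, the generic estimate $1/(q+1)$ had not been
improved.

For a curve of genus $g$, the Seshadri constant of $K$ along the
rational points equals $(2g-2)/N$. So the Drinfeld--Vl\u{a}du\c{t} bound
can be read as follows: when the genus is large, $1/(q+1)$ may be
replaced by $2/(\sqrt q-1)$. This is the statement that we generalise.

\subsection*{Our contribution}
Write $\eps(L;T)$ for the Seshadri constant of $L$ along a finite set
$T$, and $\eps(L)$ for the infimum of the Seshadri constants of $L$ at
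single points. For a curve, $\eps(K)=2g-2$. We say that a sequence
$(X_n)$ of smooth projective varieties with ample canonical class is a
{\em large family} if $\eps(K_{X_n})\to\infty$. For surfaces, this just
means that $K^2$ and the least canonical degree of a curve both go to
infinity (Proposition~\ref{prop:surfaces}). Put
\begin{equation}\label{eq:sigma}\tag{$*$}
  \sigma_d(q):=d\left(\frac{q-1}{\big(q^{d/(d+1)}-1\big)^{(d+1)/d}}-1\right).
\end{equation}
Then $\sigma_1(q)=2/(\sqrt q-1)$, and for fixed $d$ and $q\to\infty$,
\[
  \sigma_d(q)=\frac{d+1}{q^{d/(d+1)}-1}\,\Big(1-O\big(q^{-1/(d+1)}\big)\Big).
\]

\begin{mainthm}
  Let $d\geq 1$ and let $q$ be a prime power.
  \begin{enumerate}[\rm (i)]
  \item Every large family of $d$--dimensional varieties over $\Fq$
    satisfies
    \[
      \liminf_{n\to\infty}\ \eps\big(K_{X_n};X_n(\Fq)\big)\ \geq\ \sigma_d(q).
    \]
  \item If $q$ is a $(d+1)$--th power, there is a large family of
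    $d$--dimensional varieties over $\Fq$, forming an \'etale tower,
    such that for all $n$
    \[
      \eps\big(K_{X_n};X_n(\Fq)\big)\ \leq\ \frac{d+1}{q^{d/(d+1)}-1}\cdot
    \]
  \end{enumerate}
\end{mainthm}

Thus the square root of the theory of curves becomes the power
$d/(d+1)$, and the role of squares is played by $(d+1)$--th powers. For
surfaces, (i) says that a curve $C\subset X_n$ has at most about
$\frac13q^{2/3}\,K\cdot C$ rational points, even when they are counted
with multiplicities.

In \S~\ref{sec:ineq}, we prove an effective inequality for any curve on
any smooth projective variety (Theorem~\ref{thm:ineq}). In dimension one
it reduces to the Weil--Oesterl\'e bounds, but its proof uses neither
zeta functions nor the Riemann hypothesis. In \S~\ref{sec:DV}, we derive
part (i) and apply it to codes. For large families of surfaces, the
threshold for $N/K^2$ drops from $2(q+1)$ to
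$2/\sigma_2(q)\sim\frac23q^{2/3}$.

In \S~\ref{sec:towers}, we extend Ihara's inequality to large \'etale
towers in any dimension. In particular, a single split point forces the
base to be of general type. We then prove part (ii) with the Shimura
varieties of Harris and Taylor.

For $d\geq2$, a relative gap of order $q^{-1/(d+1)}$ remains between (i)
and (ii). This and other open problems are discussed in
\S~\ref{sec:open}.

\section{Points of small degree on the curves of a variety}\label{sec:ineq}

\subsection{Context and notation}

\subsubsection{Context}
Let $k$ be an algebraic closure of $\Fq$. Throughout, $X$ is a smooth
projective geometrically connected variety of dimension $d\geq1$ over
$\Fq$, with canonical class $K=K_X$, and $\Xbar$ is its base change to
$k$. A {\em point} is an element of $X(k)$. A {\em curve} is an integral
closed curve of $\Xbar$, which need not be defined over $\Fq$. Divisors
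named $L$ or $G$ are always defined over $\Fq$.

We denote by $F:\Xbar\to\Xbar$ the $k$--linear Frobenius endomorphism.
The {\em degree} of a point is the size of its orbit under $F$. The
pullback by $F$ of any local function is a $q$--th power, and we have
\begin{equation}\label{eq:frob}
  F^*L\sim qL\qquad\text{and}\qquad F^*\fm_{F(x)}\subseteq\fm_x^q.
\end{equation}

\medskip
\noindent{\bf Caution.} All sums below run over geometric points. A
closed point of degree $e$ is therefore counted $e$ times.

\subsubsection{Multiplicities}
Let $C$ be a curve and $\nu:\widetilde C\to\Xbar$ its normalisation. For
$P\in\widetilde C(k)$ above $x$, let $\mu_P$ be the least valuation at
$P$ of an element of $\nu^*\fm_x$. Then
$\mult_xC=\sum_{\nu(P)=x}\mu_P$, which is $0$ if $x\notin C$.

\subsubsection{Seshadri constants}
Let $L$ be ample and let $T$ be a finite set of points. We set
\[
  \eps(L;T):=\inf_{C}\ \frac{L\cdot C}{\sum_{x\in T}\mult_xC}
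  \qquad\text{and}\qquad
  \eps(L):=\inf_{x\in X(k)}\eps(L;x),
\]
where $C$ runs over the curves meeting $T$. Let $\pi$ be the blowup of
$\Xbar$ along $T$, with exceptional divisor $E$; for $d=1$, $\pi$ is the
identity and $E$ is the reduced divisor $T$. Then $\pi^*L-tE$ is nef
exactly for $0\leq t\leq\eps(L;T)$ among $t\geq0$, and ample exactly for
$t<\eps(L;T)$ among $t>0$ (see \cite[Chapter 5]{Laz}). Take the top
power of the nef class $\pi^*L-\eps(L;T)E$, or intersect its $(d-1)$--th
power with the strict transform of an effective divisor $D$. This gives
\begin{equation}\label{eq:volume}
  \eps(L;T)^d\,|T|\leq L^d
  \qquad\text{and}\qquad
  \eps(L;T)^{d-1}\sum_{x\in T}\mult_xD\leq D\cdot L^{d-1}.
\end{equation}

\subsection{The main inequality}
For $u\geq0$, put
\[
  \psi(u):=d\left((1+u)^{1+1/d}-1-u^{1+1/d}\right).
\]
We have $\psi(0)=0$ and $\psi'(u)=(d+1)\big((1+u)^{1/d}-u^{1/d}\big)$.
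Hence $\psi$ is increasing, and
\begin{equation}\label{eq:psi}
  (d+1)u-d\,u^{1+1/d}\ \leq\ \psi(u)\ \leq\ (d+1)u.
\end{equation}

\begin{thm}\label{thm:ineq}
  Let $L$ be an ample divisor on $X$, let $C$ be a curve, $s\geq1$ an
  integer and $y\in C$ a point of degree larger than $s$. Let
  $a_0,\dots,a_s$ be positive real numbers such that
  $a_0+\dots+a_s\leq\eps(L;y)$, and put $a_i=0$ for $i>s$. Then
  \begin{equation}\label{eq:main}
    \sum_{i=0}^s q^i\Big((d+1)a_i^d\,L+a_i^{d+1}K\Big)\cdot C
    \ \geq\ \sum_{\deg x\leq s}c_{\deg x}\,\mult_xC,
  \end{equation}
  where
  \[
    c_e:=\sum_{i=0}^s q^ia_i^{d+1}\,
    \psi\Big(\sum_{j\geq1}\big(a_{i+je}/a_i\big)^d\Big).
  \]
\end{thm}

\begin{exmp}\label{ex:curves}
  Let $X$ be a curve of genus $g$ and put $N_r=|X(\F_{q^r})|$. Here
  $\psi(u)=2u$ and $\eps(L;y)=\deg L$. Scale the $a_i$ so that their sum
  is $\deg L$. Then \eqref{eq:main} becomes
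  \[
    \sum_{i<j}q^ia_ia_j\,\big(N_{j-i}-1-q^{j-i}\big)\ \leq\ g\sum_iq^ia_i^2 .
  \]
  This is the inequality given by the explicit formulae \cite{Serre} for
  the test function $\big|\sum_j q^{j/2}a_jz^j\big|^2$ on the unit
  circle. For $s=1$ and $a_0=\sqrt q\,a_1$, it is Weil's upper bound
  $N_1\leq q+1+2g\sqrt q$.
\end{exmp}

The idea of the proof is to let a point $P$ move along $C$, and to
evaluate the sections of $mL$ on fat points of orders
$ma_0,\dots,ma_s$ centred at $P,F(P),\dots,F^s(P)$. This gives a nonzero
determinant on $C$, whose degree involves only $L$ and $K$. When $P$
reaches a point of small degree, some of the fat points collide and the
determinant vanishes to a high order.

\subsection{Two preliminary lemmas}
The first lemma will show that the determinant is nonzero.

\begin{lem}\label{lem:separation}
  Let $y$ be a point of degree larger than $s$ and put $y_i=F^i(y)$. Let
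  $a_0,\dots,a_s$ be positive rational numbers with
  $\sum a_i<\eps(L;y)$. Then, for all sufficiently large and divisible
  $m$, the evaluation map
  \[
    \mathrm H^0(\Xbar,mL)\longrightarrow
    \bigoplus_{i=0}^s\cO(mL)\otimes\cO_{\Xbar}/\fm_{y_i}^{ma_i}
  \]
  is surjective.
\end{lem}

\begin{proof}
  The points $y_0,\dots,y_s$ are distinct and Galois conjugate. Since
  $L$ is defined over $\Fq$, it has the same Seshadri constant $\eps$ at
  each of them. Let $\pi$ be their blowup, with exceptional divisors
  $E_i$. Each class $\pi^*L-\eps E_i$ is nef. By convexity,
  $\pi^*L-t\sum a_iE_i$ is nef for $t=\eps/\sum a_i>1$. It is ample for
  small $t>0$, hence also for $t=1$.

  By Serre vanishing, $m(\pi^*L-\sum a_iE_i)$ has no $\mathrm H^1$ for
  $m$ large and divisible. Its direct image is
  $\cO(mL)\otimes\prod_i\fm_{y_i}^{ma_i}$, which has no $\mathrm H^1$
  either, by the Leray spectral sequence. The lemma follows.
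\end{proof}

The second lemma measures a collision. For $\alpha\in\N^d$, write
$|\alpha|$ for the sum of its entries. For an integer $r\geq0$, let
$\Phi(r)$ be the least value of $\sum_{\alpha\in S}|\alpha|$ over the
subsets $S\subset\N^d$ with $r$ elements. The number of $\beta\in\N^d$
with $|\beta|<n$ is $r(n):=\binom{n+d-1}{d}\sim n^d/d!$, and
\begin{equation}\label{eq:Phi}
  \Phi(r(n))=\sum_{|\beta|<n}|\beta|
  =\sum_{j<n}j\binom{j+d-1}{d-1}\sim\frac{d\,n^{d+1}}{(d+1)!}\cdot
\end{equation}
Since $\Phi$ is nondecreasing, we get for any $\theta>0$, as
$m\to\infty$,
\begin{equation}\label{eq:Phi_asymp}
  r\sim\frac{\theta\,m^d}{d!}\quad\Longrightarrow\quad
  \Phi(r)\sim\frac{d\,\theta^{1+1/d}\,m^{d+1}}{(d+1)!}\cdot
\end{equation}
We denote by $D^\beta$ the Hasse derivatives on $k[[z_1,\dots,z_d]]$, so
that $D^\beta z^\alpha=\binom\alpha\beta z^{\alpha-\beta}$.

\begin{lem}\label{lem:collision}
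  Let $0<w_1\leq\dots\leq w_h$ and $n_1,\dots,n_h\geq1$ be integers. For
  each $i$, let $\zeta_i\in k[[t]]^d$ have all its coordinates of
  valuation at least $w_i$. Put $r_i=r(n_i)$, $R_i=r_i+\dots+r_h$ and
  $R_{h+1}=0$. Let $f$ be a row vector with entries in
  $k[[z_1,\dots,z_d]]$, and consider the matrix with rows
  \[
    (D^\beta f)(\zeta_i),\qquad 1\leq i\leq h,\quad|\beta|<n_i .
  \]
  Then each of its minors of size $R_1$ has valuation at least
  \[
    \sum_{i=1}^hw_i\big(\Phi(R_i)-\Phi(R_{i+1})-\Phi(r_i)\big).
  \]
\end{lem}

\begin{proof}
  Write $f=\sum_\alpha f_\alpha z^\alpha$, where the $f_\alpha$ are row
  vectors with entries in $k$. The row of index $(i,\beta)$ is the
  $t$--adically convergent sum
  \[
    \sum_{\alpha\geq\beta}\binom\alpha\beta\zeta_i^{\alpha-\beta}f_\alpha .
  \]
  Expand the exterior product of all the rows by multilinearity. There
  is one term for each choice of exponents $\alpha(i,\beta)\geq\beta$.
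  This term vanishes unless the $\alpha(i,\beta)$ are pairwise distinct,
  because it contains the exterior product of the $f_{\alpha(i,\beta)}$.

  Consider a nonzero term and put $S_i=\sum_\beta|\alpha(i,\beta)|$. By
  \eqref{eq:Phi}, its valuation is at least
  $\sum_iw_i(S_i-\Phi(r_i))$. Since the exponents are distinct, we have
  $S_i+\dots+S_h\geq\Phi(R_i)$ for every $i$. With $w_0=0$, summation by
  parts gives
  \begin{align*}
    \sum_iw_iS_i&=\sum_i(w_i-w_{i-1})(S_i+\dots+S_h)\\
    &\geq\sum_i(w_i-w_{i-1})\Phi(R_i)
    =\sum_iw_i\big(\Phi(R_i)-\Phi(R_{i+1})\big).
  \end{align*}
  The minors are the coordinates of the exterior product, so they
  satisfy the stated bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ineq}}
Both sides of \eqref{eq:main} are continuous in $(a_0,\dots,a_s)$. So we
may assume that the $a_i$ are rational and that $\sum a_i<\eps(L;y)$.
Let $m$ be as in Lemma~\ref{lem:separation}. Put $n_i=ma_i$ and
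$r_i=r(n_i)$ for $0\leq i\leq s$, and $r_i=0$ for $i>s$.

\medskip
\noindent{\bf Step 1. A vector bundle on the curve.}
Let $\cJ_i$ be the bundle of principal parts of order $n_i-1$ of
$\cO(mL)$. Its fibre at a point $x$ is
$\cO(mL)\otimes\cO_{\Xbar}/\fm_x^{n_i}$, and its rank is $r_i$. It has a
filtration with graded pieces
$\mathrm{Sym}^j\Omega^1_X\otimes\cO(mL)$ for $0\leq j<n_i$. By the
splitting principle,
$c_1(\mathrm{Sym}^j\Omega^1_X)=\frac jd\binom{j+d-1}{d-1}K$. Hence
\[
  c_1(\cJ_i)=r_i\,mL+\frac{\Phi(r_i)}{d}\,K .
\]
Let $\nu:\widetilde C\to\Xbar$ be the normalisation of $C$. Put
$\nu_i=F^i\circ\nu$ and $\cE=\bigoplus_{i=0}^s\nu_i^*\cJ_i$. By
\eqref{eq:frob},
\begin{equation}\label{eq:degree}
  \deg\cE=\sum_{i=0}^sq^i\Big(r_i\,mL+\frac{\Phi(r_i)}dK\Big)\cdot C .
\end{equation}

\medskip
\noindent{\bf Step 2. A nonzero determinant.}
Taking jets gives a $k$--linear map
$\mathrm H^0(\Xbar,mL)\to\mathrm H^0(\widetilde C,\cE)$. By
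Lemma~\ref{lem:separation}, its image spans the fibre of $\cE$ at a
point above $y$. Choose $r_0+\dots+r_s$ sections of $mL$ which give a
basis of this fibre. The exterior product of their images is a nonzero
section $W$ of $\det\cE$.

\medskip
\noindent{\bf Step 3. Its zeros.}
Let $P\in\widetilde C(k)$ lie above a point $x$ of degree $e\leq s$, and
let $t$ be a local parameter at $P$. Fix a residue class modulo $e$. For
all $i$ in this class, $\nu_i$ sends $P$ to the same point $x'$. Choose
local parameters $z=(z_1,\dots,z_d)$ at $x'$ and a local generator of
$\cO(mL)$. The chosen sections then form a row vector $f$ of power series
in $z$.

These choices also trivialise $\cJ_i$ near $x'$, in such a way that the
coordinates of a jet are the Hasse derivatives of order less than $n_i$.
So the rows of $W$ coming from $\nu_i^*\cJ_i$ are the
$(D^\beta f)(\zeta_i)$ with $|\beta|<n_i$, where $\zeta_i=\nu_i^*z$. By
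\eqref{eq:frob}, the coordinates of $\zeta_i$ have valuation at least
$q^i\mu_P$.

Apply Lemma~\ref{lem:collision} to the block of rows attached to each
residue class, and expand $W$ along these $e$ blocks by Laplace's
formula. With $R_{i,e}=\sum_{j\geq0}r_{i+je}$, we obtain
\[
  v_P(W)\ \geq\ \mu_P\,\gamma_e(m),\qquad
  \gamma_e(m):=\sum_{i=0}^sq^i
  \big(\Phi(R_{i,e})-\Phi(R_{i+e,e})-\Phi(r_i)\big).
\]
Since $W$ is a nonzero global section of $\det\cE$, it follows that
\begin{equation}\label{eq:finite_m}
  \deg\cE\ \geq\ \sum_{\deg x\leq s}\gamma_{\deg x}(m)\,\mult_xC .
\end{equation}

\medskip
\noindent{\bf Step 4. The limit.}
Multiply \eqref{eq:finite_m} by $(d+1)!/m^{d+1}$ and let $m\to\infty$.
By \eqref{eq:degree} and \eqref{eq:Phi}, the left--hand side tends to
that of \eqref{eq:main}. Put $\theta_{i,e}=\sum_{j\geq1}a_{i+je}^d$. By
\eqref{eq:Phi_asymp}, the rescaled $\gamma_e(m)$ tends to
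\[
  \sum_{i=0}^sq^i\,d\Big((a_i^d+\theta_{i,e})^{1+1/d}
  -\theta_{i,e}^{1+1/d}-a_i^{d+1}\Big)
  =\sum_{i=0}^sq^ia_i^{d+1}\psi\big(\theta_{i,e}/a_i^d\big)=c_e .
\]
This proves the theorem. \qed

\subsection{Previous methods in the literature}
For curves, a Wronskian mixing derivatives with one Frobenius image was
introduced by St\"ohr and Voloch \cite{SV}. Arakelian and Borges
\cite{AB} used two Frobenius iterates. Hallouin and Perret \cite{HP}
derived the Weil--Oesterl\'e and Drinfeld--Vl\u{a}du\c{t} bounds from
the Hodge index theorem, applied to the graphs of all the iterates. The
counting of distinct monomials in Lemma~\ref{lem:collision} is in the
spirit of the determinant method of Bombieri and Pila \cite{BP}.

In our argument every iterate carries its own fat point, and the jets
are taken on the ambient variety rather than on $C$. This is why the
bound involves $K_X\cdot C$ and does not depend on the genus or the
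singularities of $C$.

\section{The asymptotic bound}\label{sec:DV}

\subsection{A uniform statement}
Put $\lambda=q^{1/(d+1)}$ and $u=1/(\lambda^d-1)$. Then
$(1+u)^{1+1/d}=q\,u^{1+1/d}$, so the constant \eqref{eq:sigma} is
\begin{equation}\label{eq:sigma_psi}
  \sigma_d(q)=\psi\Big(\frac1{q^{d/(d+1)}-1}\Big).
\end{equation}
It is positive, and \eqref{eq:psi} gives the estimate stated in the
introduction.

\begin{thm}\label{thm:uniform}
  Let $0<\eta<1$ and $e_0\geq1$. There exist $s$ and $M$, depending only
  on $d,q,\eta$ and $e_0$, with the following property. If $L$ is ample
  on $X$, and if the curve $C$ contains a point $y$ of degree larger
  than $s$ with $\eps(L;y)\geq M$, then
  \[
    (K+\eta L)\cdot C\ \geq\
    (1-\eta)\sum_{\deg x\leq e_0}\sigma_d\big(q^{\deg x}\big)\,\mult_xC .
  \]
\end{thm}

\begin{proof}
  Put $\rho=M(1-\lambda^{-1})$ and $a_i=\rho\lambda^{-i}$ for
  $0\leq i\leq s$. Then $\sum a_i<M$ and $q^ia_i^{d+1}=\rho^{d+1}$.
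  Divide \eqref{eq:main} by $(s+1)\rho^{d+1}$. The coefficient of $K$
  becomes $1$, that of $L$ becomes
  \[
    \frac{d+1}{(s+1)\rho}\sum_{i=0}^s\lambda^i,
  \]
  and $c_e$ becomes
  \[
    \frac1{s+1}\sum_{i=0}^s
    \psi\Big(\sum_{1\leq j\leq(s-i)/e}\lambda^{-dej}\Big).
  \]
  The last expression is a nonnegative Ces\`aro mean. As $s\to\infty$,
  it tends to $\psi(1/(\lambda^{de}-1))=\sigma_d(q^e)$. First choose
  $s\geq e_0$ such that it is at least $(1-\eta)\sigma_d(q^e)$ for all
  $e\leq e_0$. Then choose $M$ such that the coefficient of $L$ is at
  most $\eta$.
\end{proof}

\begin{rem}
  The proof explains the exponent. The $i$--th fat point contributes
  $q^ia_i^{d+1}$ to the degree, so the contributions are balanced when
  the orders decrease by the factor $q^{1/(d+1)}$. The gain from a
  collision is governed by the ratio of the lengths of two consecutive
  fat points, which is $q^{-d/(d+1)}$.
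\end{rem}

\subsection{Large families}

\begin{defn}
  A sequence $(X_n)$ of smooth projective geometrically connected
  $d$--dimensional varieties over $\Fq$ is a {\em large family} if every
  $K_{X_n}$ is ample and $\eps(K_{X_n})\to\infty$.
\end{defn}

The next statement contains part (i) of the Main Theorem.

\begin{thm}\label{thm:DV}
  Every large family satisfies
  \[
    \liminf_{n\to\infty}\eps\big(K_{X_n};X_n(\Fq)\big)\geq\sigma_d(q)
    \qquad\text{and}\qquad
    \limsup_{n\to\infty}\frac{|X_n(\Fq)|}{K_{X_n}^d}\leq\sigma_d(q)^{-d}.
  \]
\end{thm}

\begin{proof}
  Every curve has points of arbitrarily large degree. So for $n$ large,
  Theorem~\ref{thm:uniform} with $L=K_{X_n}$ and $e_0=1$ applies to all
  the curves of $X_n$. It gives
  $\eps(K_{X_n};X_n(\Fq))\geq\frac{1-\eta}{1+\eta}\,\sigma_d(q)$. Letting
  $\eta\to0$ gives the first inequality, and the second one follows from
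  \eqref{eq:volume}.
\end{proof}

For surfaces, largeness has an elementary meaning.

\begin{prop}\label{prop:surfaces}
  A sequence of surfaces with ample canonical class is a large family if
  and only if both $K_{X_n}^2$ and $\min_CK_{X_n}\cdot C$ go to
  infinity, where $C$ runs over the curves of $X_n$.
\end{prop}

\begin{proof}
  The condition is necessary, since $K^2\geq\eps(K)^2$ and
  $K\cdot C\geq\eps(K)$. Conversely, fix $M>0$ and suppose that
  $K^2\geq2M^2$ and $\eps(K;y)<M$. Some curve $C$, of multiplicity
  $\mu\geq1$ at $y$, satisfies $K\cdot C<M\mu$. By the Hodge index
  theorem, $C^2\leq(K\cdot C)^2/K^2<\mu^2/2$. The arithmetic genus of
  $C$ is at least $\mu(\mu-1)/2$, so adjunction gives
  \[
    \mu(\mu-1)\leq C^2+K\cdot C+2<\frac{\mu^2}2+M\mu+2 .
  \]
  Hence $\mu<2M+6$ and $K\cdot C<M(2M+6)$. This is impossible on $X_n$
  for $n$ large.
\end{proof}

\begin{rem}
  Finitely many curves of small degree do not affect the other curves.
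  Suppose that $K^2\geq2M^2$ and that only finitely many curves have
  canonical degree less than $M(2M+6)$. The proof shows that
  $\eps(K;y)\geq M$ away from them. So Theorem~\ref{thm:uniform} applies,
  with $L=K$, to every other curve.
\end{rem}

\begin{rem}\label{rem:necessary}
  Largeness cannot be dropped from Theorem~\ref{thm:DV}. Let $D$ be a
  fixed smooth plane quartic, and let $B_n$ be curves of growing genus
  having a rational point. A fibre of $X_n=B_n\times D$ shows that
  $\eps(K_{X_n};X_n(\Fq))\leq4/|D(\Fq)|$, which is about $4/q$. So
  without largeness, the estimate $1/(q+1)$ has the right order of
  magnitude.
\end{rem}

\subsection{Application to codes from surfaces}
For $\cP\subseteq X(\Fq)$, let $C(X,\cP,G)$ be the code obtained by
evaluating $\mathrm H^0(X,G)$ at the points of $\cP$, after choosing a
basis of each fibre. When $K$ is very ample, \cite{CLP} bounds its
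minimum distance from below by $|\cP|-(q+1)\,G\cdot K$. In a large
family, the factor $q+1$ can be replaced by
$1/\sigma_2(q)\sim\frac13q^{2/3}$.

\begin{thm}\label{thm:codes}
  Let $(X_n)$ be a large family of surfaces and let
  $\cP_n\subseteq X_n(\Fq)$.
  \begin{enumerate}[\rm (i)]
  \item Let $c>1/\sigma_2(q)$. For $n$ large and for every divisor $G$
    on $X_n$, a nonzero section of $G$ vanishes at no more than
    $c\,G\cdot K_{X_n}$ rational points. Hence every nonzero word of
    $C(X_n,\cP_n,G)$ has weight at least $|\cP_n|-c\,G\cdot K_{X_n}$.
  \item Suppose that $K_{X_n}^2/|\cP_n|\to\kappa$ and
    $\chi(\cO_{X_n})/|\cP_n|\to\chi$. Let $g\geq2$ be an integer with
    $g\kappa<\sigma_2(q)$. Then the codes $C(X_n,\cP_n,gK_{X_n})$ are
    asymptotically good, with relative distance and rate satisfying
    \[
      \delta\geq1-\frac{g\kappa}{\sigma_2(q)}
      \qquad\text{and}\qquad
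      R\geq\frac{g(g-1)}2\,\kappa+\chi .
    \]
  \end{enumerate}
\end{thm}

\begin{proof}
  Part (i) follows from Theorem~\ref{thm:DV} and the second inequality
  of \eqref{eq:volume}. In (ii), it gives the bound on $\delta$, and it
  shows that the evaluation map is injective for $n$ large. Since
  $g\geq2$, Serre duality gives $h^2(gK_{X_n})=0$. The bound on $R$ then
  follows from the Riemann--Roch theorem, as in \cite{CLP}. This bound
  is positive: $\kappa\geq\sigma_2(q)^2$ by Theorem~\ref{thm:DV}, and
  $\chi\geq0$ because $\chi(\cO_X)>0$ for every surface of general type
  \cite{GSZ}.
\end{proof}

We will see in Corollary~\ref{cor:surfaces} that the constant in (i) is
optimal up to a factor $1+O(q^{-1/3})$ when $q$ is a cube, and that the
hypothesis of (ii) is met by Shimura surfaces.

\section{Infinite \'etale towers}\label{sec:towers}

By a {\em tower} over $X$ we mean a sequence
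$\dots\to X_2\to X_1\to X_0=X$ of geometrically connected varieties over
$\Fq$ such that every $\pi_n:X_n\to X$ is a finite \'etale Galois cover.
A point $x$ {\em splits totally} if, at every level, the points above $x$
have the same degree as $x$.

\begin{defn}
  A tower is {\em large} if, for every curve $C$ of $X$, the degree over
  $C$ of the irreducible components of $\pi_n^{-1}(C)$ goes to infinity.
\end{defn}

This is Koll\'ar's largeness condition, applied to the Galois group of
the tower. It holds for every infinite tower of curves. For $d\geq2$, it
excludes the towers pulled back from a variety of smaller dimension.

\subsection{Behaviour of Seshadri constants in towers}
Over the complex numbers, the growth of Seshadri constants in covers of a
variety with large fundamental group was proved by G. and L.~F. Di~Cerbo
\cite{DD}, using K\"ahler metrics. We need an algebraic argument.

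\begin{prop}\label{prop:tower}
  If the tower is large and $L$ is ample on $X$, then
  $\eps(\pi_n^*L)\to\infty$.
\end{prop}

\begin{proof}
  Put $L_n=\pi_n^*L$ and fix an integer $M\geq1$.

  \medskip
  \noindent{\bf Step 1.} Let $(y_n)$ be a compatible sequence of points.
  We show that $\eps(L_n;y_n)\geq M$ for $n$ large. Call a curve $C$ of
  $X_n$ {\em bad} if $L_n\cdot C<M\mult_{y_n}C$, and let $Z_n$ be the
  closure of the union of the bad curves. Passing from a curve to its
  image under an \'etale cover does not increase the degree and does not
  decrease the multiplicity. So the image of a bad curve is bad, and
  $Z_{n+1}$ maps into $Z_n$.

  Suppose that no $Z_n$ is empty. In each irreducible component of
  $Z_n$, the bad curves that it contains are dense; in particular it
  passes through $y_n$. The dimension of $Z_n$ takes a constant value
  $b\geq1$ for $n\geq n_0$. For such $n$, choose a $b$--dimensional
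  component $V_n$ of $Z_n$. It maps onto a component of $Z_{n_0}$.
  Keeping infinitely many $n$, we may assume that this component $V$
  does not depend on $n$. Let $\delta_n$ be the degree of $V_n\to V$.

  We claim that $\delta_n\to\infty$. Fix a curve $D$ on the
  normalisation of $V$, with image $C$ in $\Xbar$. The normalisation of
  $V_n$ is finite \'etale of degree $\delta_n$ over that of $V$. Hence
  it contains a curve of degree at most $\delta_n$ over $D$. The image
  of this curve in $\Xbar_n$ is a component of $\pi_n^{-1}(C)$, of degree
  at most $\delta_n\deg(D/C)$ over $C$. The claim follows from
  largeness.

  Thus $L_n^b\cdot V_n\to\infty$, while
  $\mult_{y_n}V_n\leq\mult_{y_{n_0}}V$. Fix $n$ with
  $L_n^b\cdot V_n>M^b\mult_{y_n}V_n$. Comparing the Hilbert function of
  $V_n$ with its Hilbert--Samuel function at $y_n$, we find for $m$
  large a nonzero section of $mL_n|_{V_n}$ which lies in
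  $\fm_{y_n}^{mM}$. For degree reasons, it vanishes on every bad curve
  contained in $V_n$. These curves are dense in $V_n$, which is a
  contradiction. So $Z_n$ is empty for $n$ large.

  \medskip
  \noindent{\bf Step 2.} Since $\pi_n$ is Galois, $\eps(L_n;y_n)$
  depends only on the image $y$ of $y_n$ in $\Xbar$. It is nondecreasing
  in $n$, and it goes to infinity by Step~1. The condition
  $\eps(L_n;y_n)>M$ is the ampleness of a line bundle on the blowup of
  $y_n$. These blowups form a proper family, so the condition defines an
  open subset of $\Xbar$. These open subsets increase with $n$ and cover
  $\Xbar$. Hence they equal $\Xbar$ for $n$ large.
\end{proof}

\subsection{Ihara's inequality in any dimension}
In the next statement, nothing is assumed about the canonical class.

\begin{thm}\label{thm:ihara}
  Suppose that $X$ carries a large tower, and let $T$ be the set of
  points which split totally in it. Then every curve $C$ satisfies
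  \[
    K_X\cdot C\ \geq\ \sum_{x\in T}\sigma_d\big(q^{\deg x}\big)\,\mult_xC .
  \]
  Consequently $K_X$ is nef and
  \[
    K_X^d\ \geq\ \sum_{x\in T}\sigma_d\big(q^{\deg x}\big)^d .
  \]
  In particular, if $T$ is not empty, then $X$ is of general type.
\end{thm}

\begin{proof}
  Fix an ample divisor $L$ on $X$, and let $\eta$ and $e_0$ be given. By
  Proposition~\ref{prop:tower}, for $n$ large Theorem~\ref{thm:uniform}
  applies to $\pi_n^*L$ and to every curve of $X_n$. Sum the resulting
  inequalities over the components of the reduced scheme
  $\pi_n^{-1}(C)$. We have $K_{X_n}=\pi_n^*K_X$. Each $x\in T$ has
  $\deg\pi_n$ preimages, all of degree $\deg x$, and $\pi_n^{-1}(C)$ has
  multiplicity $\mult_xC$ at each of them. Dividing by $\deg\pi_n$, we
  get
  \[
    (K_X+\eta L)\cdot C\geq
    (1-\eta)\sum_{x\in T,\ \deg x\leq e_0}\sigma_d(q^{\deg x})\mult_xC .
  \]
  Let $\eta\to0$, then $e_0\to\infty$. This gives the first inequality.

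  Let $\pi$ be the blowup of a finite subset $T'\subseteq T$, with
  exceptional divisors $E_x$. By the first inequality, the class
  $\pi^*K_X-\sum_{x\in T'}\sigma_d(q^{\deg x})E_x$ is nef. Its top
  self--intersection is nonnegative, which gives the second inequality.
  Finally, a nef divisor with positive top self--intersection is big.
\end{proof}

For a curve of genus $g$, the theorem reads
$\sum_{x\in T}(q^{(\deg x)/2}-1)^{-1}\leq g-1$, which is the inequality
of \cite{Ihara83}. For surfaces, it shows that the elliptic and
quasi--elliptic surfaces left undecided in \cite{CLP} carry no large
tower with a split point.

\subsection{Example: the Shimura varieties of Harris and Taylor}
We now prove part (ii) of the Main Theorem, in the following more precise
form.

\begin{thm}\label{thm:example}
  Let $q_0$ be a prime power, $d\geq1$ and $q=q_0^{d+1}$. There is a
  large tower $(X_n)$ of $d$--dimensional varieties over $\Fq$ with ample
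  canonical class, and a set $T\subseteq X_0(\Fq)$ of totally split
  points, with the following properties. Put $T_n=\pi_n^{-1}(T)$.
  \begin{enumerate}[\rm (i)]
  \item We have
    $\displaystyle|T_n|=\frac{K_{X_n}^d}{(d+1)^d}\prod_{j=1}^d(q_0^j-1)$.
  \item Some curve $C_n$ of $X_n$ satisfies
    $\displaystyle K_{X_n}\cdot C_n=\frac{d+1}{q_0^d-1}\,|C_n\cap T_n|$.
  \end{enumerate}
\end{thm}

By Proposition~\ref{prop:tower}, such a tower is a large family, and (ii)
gives the required upper bound for $\eps(K_{X_n};X_n(\Fq))$.

The geometry used here is known. The use of supersingular points as split
points goes back to \cite{Ihara81,TVZ}, and to Zink \cite{Zink} for cubic
fields. The function field analogue of (i) is in \cite{Papikian}. We
first recall the facts that we need.

\subsubsection{The varieties}
Write $q_0=p^f$ and $h=d+1$. Choose a totally real field of degree $f$ in
which $p$ is inert, and an imaginary quadratic field $E_0$ in which $p$
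splits. In their compositum $E$ we have $(p)=w\overline w$, and the
residue field of $w$ is $\F_{q_0}$. Let $\cO_w$ be the completed ring of
integers at $w$.

Following \cite[\S I.7]{HT}, choose a division algebra of dimension $h^2$
over $E$, split at $w$, and an associated group $\mathbf G$ of unitary
similitudes, of signature $(1,h-1)$ at one real place and $(0,h)$ at the
others. For a sufficiently small compact open subgroup
$U\subset\mathbf G(\mathbf A^{\infty,p})$, let $\cX_U$ be the integral
model over $\cO_w$ with no level structure at $p$. It classifies, up to
prime--to--$p$ isogeny, abelian schemes $A$ with a prime--to--$p$
polarisation, an action of an order of the division algebra, and a
level--$U$ structure. Let $S_U$ be its special fibre.

\begin{enumerate}[(F1)]
\item \cite[\S III.4]{HT} The scheme $\cX_U$ is smooth and projective of
  relative dimension $d$. For $U'$ open and normal in $U$, the map
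  $\cX_{U'}\to\cX_U$ is a finite \'etale Galois cover. We have
  $A[w^\infty]\simeq\cG^h$, where $\cG$ is a one--dimensional
  Barsotti--Tate $\cO_w$--module of height $h$, and
  $A[\overline w^\infty]$ is the dual of $A[w^\infty]$.

\item \cite{Ito}, \cite[Lemma III.4.1]{HT} Let $\omega$ be the dual of
  the Lie algebra of $\cG$. There are closed subschemes
  $S_U=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_d$, where $Y_j$ is the
  zero scheme of a section $H_j$ of $\omega^{\otimes(q_0^j-1)}$ on
  $Y_{j-1}$. This Hasse invariant is the coefficient of $t^{q_0^j}$ in
  the series $[p](t)$ of the formal group of $\cG$. So $Y_j$ is the
  locus where this formal module has height larger than $j$. At a
  geometric point of $Y_d$, the completed local ring is the Lubin--Tate
  deformation ring modulo $p$, and lifts of $H_1,\dots,H_d$ form a
  regular system of parameters. In particular $Y_d$ is finite and
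  reduced.

\item The line bundle $\omega$ is ample, and $K_{S_U}$ is numerically
  equivalent to $h\,\omega$.
\end{enumerate}

Let us recall why (F3) holds. The action of the division algebra splits
$\mathrm H^1_{\mathrm{dR}}(A)$ into summands of rank $h$. They carry flat
connections on the generic fibre. So their determinants are numerically
trivial there, and by specialisation also on $S_U$. The Hodge filtration
is nontrivial only on $h$ copies of one summand $\cH$, where it is
$\omega\subset\cH$, and on $h$ copies of its dual. The Kodaira--Spencer
isomorphism \cite[\S2.3.5]{Lan} identifies the tangent bundle with
$\mathcal Hom(\omega,\cH/\omega)$, whence $K_{S_U}\equiv h\,\omega$.
Finally, the determinant of the Hodge bundle of $A$ is ample
\cite[Theorem 7.2.4.1]{Lan}, and it is numerically equivalent to
$2h\,\omega$.

\subsubsection{Proof of Theorem~\ref{thm:example}}
Since $\omega$ is ample and $Y_d$ is finite, each $Y_j$ is nonempty and
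of pure dimension $d-j$. We regard $S_U$ as a variety over $\Fq$.

\medskip
\noindent{\bf Step 1. The Frobenius on $Y_d$.}
Consider the ideal $\fa=w\,\overline w^{\,fh-1}$, which satisfies
$\fa\overline\fa=(q)$. Let $\phi:A\to A'=A/A[\fa]=\fa^{-1}\otimes A$ be
the quotient map. Give $A'$ the induced action, the level structure
transported by $\phi$, and the polarisation whose pullback by $\phi$ is
$q$ times that of $A$. This defines an automorphism $\tau$ of $\cX_U$,
which commutes with the changes of level and with their Galois groups.

The automorphism $\tau$ has finite order. Indeed, some power of $\fa$ is
generated by an element of $E_0$ which is a unit away from $p$. The
corresponding power of $\tau$ multiplies the level structure by this
element, and some power of this element lies in $U$.

At a point of $Y_d$, the group $\cG$ is connected of dimension one and
$\cG[p]$ has order $q$. So the kernel of the relative Frobenius $\Fr_q$
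on $\cG$ is $\cG[p]$. By duality, its kernel on $\cG^\vee$ is
$\cG^\vee[q/p]$. Hence $\Fr_q:A\to A^{(q)}$ has kernel $A[\fa]$. This
isogeny respects the action and the level structure, and it multiplies
the polarisation by $q$. Therefore $F$ and $\tau$ agree on $Y_d(k)$.

\medskip
\noindent{\bf Step 2. The tower.}
Since $\tau$ has finite order, $S_U$ has a twist $S_U'$ over $\Fq$ whose
Frobenius endomorphism is $\tau^{-1}\circ F$. The covers of (F1) and
their Galois groups descend to these twists. By Step~1, all the points of
$Y_d$ are rational on $S'_U$, for every $U$.

Choose a decreasing sequence $U=U_0\supset U_1\supset\cdots$ of open
normal subgroups with trivial intersection. Choose compatible points of
$Y_d$ at these levels, and let $X_n$ be the connected component of
$S'_{U_n}$ through the chosen point. It has a rational point, so it is
geometrically connected. The $X_n$ form a tower, and their canonical
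classes are ample by (F3). Put $T=Y_d\cap X_0$. Then $T_n=Y_d\cap X_n$
consists of rational points, so $T$ splits totally.

\medskip
\noindent{\bf Step 3. The tower is large.}
Suppose that it is not. Then, for some curve $C$ of $X_0$, the degrees of
a compatible sequence of components above $C$ are eventually constant.
So some smooth projective connected curve $D$, finite over $C$, lifts
compatibly to all levels. The level structures then trivialise the
rational $\ell$--adic Tate module of $A$ over $D$, for any prime
$\ell\neq p$.

Descend $D$ and $A_D$ to a finite field. The $\ell$--adic local system is
geometrically constant. Hence the Frobenius eigenvalues at a closed point
of degree $e$ are the $e$--th powers of fixed numbers, and the $p$--rank
of $A$ is constant along $D$. By (F1), the formal part of $\cG$ then has
constant height $j$ along $C$. We have $j\leq d$, because $Y_d$ is
finite. Thus $C\subseteq Y_{j-1}$ and $H_j$ has no zero on $C$. This
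contradicts the ampleness of $\omega$.

\medskip
\noindent{\bf Step 4. Intersection numbers.}
By (F2), the reduced scheme $T_n$ is cut out in $X_n$ by
$H_1,\dots,H_d$ in succession, with the dimension dropping at each step.
So $|T_n|=\prod_j(q_0^j-1)\cdot\omega^d$, where $\omega^d$ is computed on
$X_n$. With (F3), this gives (i).

Let $C_n$ be an irreducible component of $Y_{d-1}\cap\Xbar_n$. By (F2),
it is smooth at the points of $C_n\cap T_n$, and $H_d$ has simple zeros
at these points and no other zero on $C_n$. Hence
\[
  |C_n\cap T_n|=(q_0^d-1)\,\omega\cdot C_n
  =\frac{q_0^d-1}{d+1}\,K_{X_n}\cdot C_n ,
\]
which is (ii). \qed

\subsubsection{The case of surfaces}

\begin{cor}\label{cor:surfaces}
  Let $q=q_0^3$.
  \begin{enumerate}[\rm (i)]
  \item The conclusion of Theorem~\ref{thm:codes}{\rm (i)} fails for
    some large family as soon as $c<(q^{2/3}-1)/3$.
  \item If $q_0\geq8$, the surfaces of Theorem~\ref{thm:example} with
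    $\cP_n=T_n$ satisfy the hypothesis of
    Theorem~\ref{thm:codes}{\rm (ii)} for $g=2$.
  \end{enumerate}
\end{cor}

\begin{proof}
  The divisor $G=Y_1\cap X_n$ is stable under $\tau^{-1}\circ F$, so it
  is defined over $\Fq$. It contains the set $T_n$, which has
  $\frac13(q_0^2-1)\,G\cdot K_{X_n}$ elements. This proves (i).

  In an \'etale tower, the two ratios of Theorem~\ref{thm:codes}(ii) are
  constant. By Theorem~\ref{thm:example}(i), \eqref{eq:sigma_psi} and
  \eqref{eq:psi},
  \[
    \kappa=\frac9{(q_0-1)(q_0^2-1)}
    \qquad\text{and}\qquad
    \sigma_2(q)\geq\frac1{q_0^2-1}\Big(3-\frac2{\sqrt{q_0^2-1}}\Big).
  \]
  Hence $2\kappa<\sigma_2(q)$ for $q_0\geq8$, which proves (ii).
\end{proof}

This value of $\kappa$ is about $9/q$. It does not satisfy the condition
$\kappa<1/(2(q+1))$ of \cite{CLP} for any $q$.

\section{Open problems}\label{sec:open}

\subsection{Higher Ihara constants}
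The results above suggest defining
\[
  A_d(q):=\sup\ \limsup_{n\to\infty}\
  \frac{d+1}{\eps\big(K_{X_n};X_n(\Fq)\big)},
\]
where the supremum runs over the large families of dimension $d$. Then
$A_1(q)=A(q)$. The Main Theorem says that
$A_d(q)\leq(d+1)/\sigma_d(q)$ for all $q$. For fixed $d$, and $q$ running
over the $(d+1)$--th powers, it gives
\[
  q^{d/(d+1)}-1\ \leq\ A_d(q)\ \leq\
  q^{d/(d+1)}\Big(1+O\big(q^{-1/(d+1)}\big)\Big).
\]
We do not know the exact value of $A_d(q)$ for any $d\geq2$.

\medskip
\textit{Questions.} Is $A_2(q_0^3)=q_0^2-1$? What is the order of
magnitude of $A_2(p^2)$ for $p$ prime? Products of curves and
Theorem~\ref{thm:DV} place it between $p$ and $p^{4/3}$.

\subsection{The number of points}
For large families of surfaces, Theorem~\ref{thm:DV} bounds
$|X(\Fq)|/K^2$ by about $\frac19q^{4/3}$, to be compared with the bound
$(q+1)^2$ of \cite{CLP}. We do not claim that this consequence is
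optimal. In dimension $d$ it has order $q^{d^2/(d+1)}$, whereas the split
points of Theorem~\ref{thm:example} give $q^{d/2}$.

\medskip
\textit{Question.} Can the determinant of \S~\ref{sec:ineq} be refined so
as to reach the exponent $d/2$?

\end{document}
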